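\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\Ecal{{\mathcal E}}
\def\Ocal{{\mathcal O}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ch{\operatorname{ch}}
\newcommand\reg{\operatorname{reg}}
\newcommand\ord{\operatorname{ord}}
\newcommand\dlog{\operatorname{dlog}}
\newcommand\irr{\mathrm{irr}}
\newcommand\sm{\mathrm{sm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
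\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Characteristic classes of K\"ahler groups]{Characteristic classes of K\"ahler groups lie in Milnor $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A representation of a group $\Gamma$ over a field $F$ defines maps from $H_i(\Gamma,\QQ)$ to $K_i(F)\otimes\QQ$. We prove that these take values in Milnor $K$-theory whenever $\Gamma$ is the fundamental group of a compact K\"ahler manifold and $F$ has characteristic zero. This lifts Reznikov's theorem on flat bundles from regulators to $K$-theory itself. It shows that the classes coming from K\"ahler groups obey the rigidity conjecture and the Beilinson--Soul\'e vanishing conjecture.

We also show that on a component of the character variety containing an irreducible representation, the characteristic forms of Biswas and Looijenga determine these classes up to symbols with an algebraic entry.
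\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be the fundamental group of a compact connected K\"ahler manifold $X$. A theorem of Reznikov \cite{Re}, conjectured by Bloch, says that the Cheeger--Chern--Simons classes of a flat vector bundle on $X$ are torsion in degrees $\ge 3$. A \emph{family} of flat bundles has further invariants. Biswas and Looijenga \cite{BL} attach to it closed $n$-forms on the parameter space with values in $H^n(\Gamma,\CC)$, among which is the symplectic form of Goldman \cite{Go}, and they leave open how these forms are related to secondary classes. Both kinds of invariant are realizations of a single class in algebraic $K$-theory. Our purpose is to show that for a K\"ahler group this class is a sum of symbols, and that the forms come close to determining it.

We recall the definition of the class. For a commutative ring $R$, block sum makes $H_\bullet(\GL(R),\QQ)$ a Hopf algebra, whose space of indecomposables in degree $i>0$ is $K_i(R)_\QQ$. So a representation $\rho:\Gamma\to\GL_r(R)$ and an element $z\in H_i(\Gamma,\QQ)$ determine
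\[
[\rho,z]\in K_i(R)_\QQ .
\]
For a field $F$, the Adams operations give a decomposition by weight,
\[
K_i(F)_\QQ=\bigoplus_{1\le n\le i}K_i^{(n)}(F),\qquad K_i^{(n)}(F)=H^{2n-i}_{\mathcal M}(F,\QQ(n)).
\]
The summand of weight $i$ is the Milnor group $K_i^M(F)_\QQ$, spanned by the symbols $\{f_1,\dots,f_i\}$ with $f_a\in F^\times$; see \cite{So}.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a K\"ahler group and $F$ a field of characteristic zero. For every representation $\rho:\Gamma\to\GL_r(F)$, every $i>0$ and every $z\in H_i(\Gamma,\QQ)$, the class $[\rho,z]$ lies in $K_i^M(F)_\QQ$.
\end{theorem}

Let us see what this adds to Reznikov's theorem. Over $\Qbar$, the groups $K_i\otimes\QQ$ with $i>1$ are detected by regulators \cite{Bo}, and for this field Theorem \ref{thm:main} is in essence his result. Over $\CC$ the regulators of a representation agree with those of a specialization to $\Qbar$, but the $K$-theory class cannot be treated in that way. For $i=3$ this would require the rigidity conjecture $K_3^{\mathrm{ind}}(\CC)=K_3^{\mathrm{ind}}(\Qbar)$, which is open (see \cite{Sa}). In higher degree specialization really loses information. If $0\ne x\in K_3(\Qbar)_\QQ$ and $t_1,\dots,t_m\in\CC$ are algebraically independent, $m\ge1$, then $x\cdot\{t_1,\dots,t_m\}$ is nonzero of degree $m+3$ and weight $m+2$, and yet all its specializations to $\Qbar$ vanish. The theorem also covers the weights $n\le i/2$, where the vanishing of $K_i^{(n)}(F)$ is the Beilinson--Soul\'e conjecture.

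\begin{corollary}\label{cor:main}
Let $\Gamma$ be a K\"ahler group.
\begin{enumerate}
\item Every homomorphism from $\Gamma$ to the discrete group $\SL_2(\CC)$ induces the zero map on $H_3(-,\QQ)$.
\item If $\rho$ is a self-dual representation of $\Gamma$ in characteristic zero, then $[\rho,z]=0$ for all $z$ of odd degree.
\item Let $\rho$ be an algebraic family of representations of $\Gamma$ over a smooth complex variety $S$, let $z\in H_i(\Gamma,\QQ)$ and let $n<i$. Then the weight $n$ part of $[\rho,z]$ vanishes locally for the Zariski topology of $S$, and hence so does its Chern--Simons realization in $H^{2n-i-1}(S,\CC/\QQ(n))$.
\end{enumerate}
\end{corollary}

The part of top weight is in general nonzero, and this is where the forms come in. For a representation $\rho$ over a field $F\supset\Qbar$ and $z\in H_n(\Gamma,\QQ)$, let $\Psi_n(\rho,z)\in\Omega^n_{F/\Qbar}$ be the value on $z$ of the cocycle
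\begin{equation}\label{eqn:cocycle}
(\gamma_1,\dots,\gamma_n)\longmapsto
\tr\big(d\rho(\gamma_1)\wedge\dots\wedge d\rho(\gamma_n)\cdot\rho(\gamma_1\cdots\gamma_n)^{-1}\big).
\end{equation}
This cocycle is the trace of the $n$th cup power of the Kodaira--Spencer cocycle $d\rho\cdot\rho^{-1}$. Up to a constant, $\Psi_n$ is therefore the characteristic form of \cite{BL} for the invariant polynomial $\tr(A^n)$. Write $\chi_r$ for the character variety $\Hom(\Gamma,\GL_r)/\!\!/\GL_r$.

\begin{theorem}\label{thm:forms}
Let $\Gamma$ be a K\"ahler group, $n>0$ and $z\in H_n(\Gamma,\QQ)$. Then $\Psi_n(\rho,z)=\pm\, n!\,\dlog[\rho,z]$. If $Z$ is an irreducible component of $\chi_r$ over $\Qbar$ which contains an irreducible representation, then the following are equivalent:
\begin{enumerate}
\item the form $\Psi_n(-,z)$ vanishes at the generic point of $Z$;
\item $[\rho,z]\in\Qbar^\times\cdot K^M_{n-1}(F)_\QQ$ for every field $F\supset\Qbar$ and every representation $\rho$ over $F$ whose character lies in $Z$.
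\end{enumerate}
\end{theorem}

The two theorems are proved together. The class of the generic representation of $Z$ has no residues at finite distance, and we show that such a class is determined by its realizations. This rests on two facts. The first, proved in Section \ref{sect:unramified}, is a purity theorem for rational $K$-theory on log terminal singularities. It yields a vanishing criterion on any log Calabi--Yau pair with maximal intersection. The second, proved in Section \ref{sect:character}, is that $Z$ has a birational model of this kind. Here Goldman's form is essential: its top power is the Calabi--Yau form, and the energy of harmonic metrics solves the corresponding Monge--Amp\`ere equation. In Section \ref{sect:universal} we show that the regulators of a family vanish in weight $<i$, and conclude.

Reznikov's theorem has been extended in another direction, to canonical extensions, by Iyer and Simpson \cite{IS}. Secondary invariants of variations of flat connections, and the question of their rationality, are discussed by Iyer \cite{Iy}. For character varieties of curves, log Calabi--Yau compactifications were obtained by other methods in \cite{Wh, MMS, AB, Su}.

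Several of our tools are borrowed. The circle action and the K\"ahler potential are due to Hitchin \cite{Hi}, and in higher dimension to Simpson \cite{Si} and Fujiki \cite{Fu}. Simpson's action is already used in the second proof in \cite{Re}. The minimal model program has served to compare a log terminal singularity with its resolution for dual complexes \cite{dFKX} and for zero-cycles and Kato homology \cite{Ti}.

\section{Unramified classes on log Calabi--Yau pairs}\label{sect:unramified}

\subsection{Purity for log terminal singularities}

In this section $k$ is an algebraically closed field of characteristic zero and varieties are quasi-projective. We use \cite{Ko} as a general reference for klt and dlt pairs. A normal variety $Y$ is of \emph{klt type} if $(Y,\Delta)$ is klt for some $\Delta$. The variety underlying a dlt pair is of klt type.

Let $A$ be a cycle module over $k$ in the sense of Rost \cite{Ro}, with values in $\QQ$-vector spaces. The main example is $A(L)=K_\bullet(L)_\QQ$. For a normal variety $Y$, let $A^0(Y)$ be the group of elements of $A$ of its function field whose residue $\partial_W$ vanishes for each prime divisor $W\subset Y$. We need the following properties; see \cite[\S\S1--3 and \S12]{Ro}.
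\begin{enumerate}
\item[(C1)] $A(L)$ is a module over $K^M_\bullet(L)$, and $\partial(\{u\}\xi)=-\{\bar u\}\partial\xi$ for a unit $u$. For a finite extension, restriction followed by the norm is multiplication by the degree. Restriction to any field extension is injective.
\item[(C2)] Let $W$ be a normal prime divisor of $Y$ and $x$ a prime divisor of $W$. If $\xi$ has no residue along the other prime divisors of $Y$ which contain $x$, then $\partial_x\partial_W\xi=0$.
\item[(C3)] On smooth varieties over a field $L$, the functor $A^0$ is contravariant, compatibly with multiplication by units, and $A^0(\PP^1_L)=A(L)$.
\item[(C4)] On a smooth projective curve over $L$, the norms to $L$ of the residues of any element add up to zero.
\end{enumerate}

The next lemma is a standard variant of an argument of Bloch and Srinivas \cite{BS}.

\begin{lemma}\label{lemma:rc}
If $P$ is a smooth projective variety over $L$ which is geometrically integral and rationally connected, then $A^0(P)=A(L)$.
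\end{lemma}

\begin{proof}
Let $\xi\in A^0(P)$ and let $x$ be a closed point of $P$, with residue field $L_1$. Over a finite extension of $L_1(P)$ there is a morphism $\PP^1\to P$ joining $x$ to the generic point. By (C3) and (C1), $\xi$ and $x^*\xi$ have the same image in $A(L_1(P))$. Taking the norm to $L(P)$ shows that $[L_1:L]\,\xi$ comes from $A(L)$.
\end{proof}

\begin{proposition}\label{prop:purity}
Let $Y$ be of klt type and $\xi\in A^0(Y)$. Then $\partial_v\xi=0$ for every divisorial valuation $v$ with a center on $Y$.
\end{proposition}

\begin{proof}
We use induction on $\dim Y$. Choose $\Delta$ with $(Y,\Delta)$ klt, and a projective log resolution $Y_0\to Y$ on which $v$ is a divisor. Let $\Delta_0$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Over $Y$, the divisor $K_{Y_0}+\Delta_0$ is $\QQ$-linearly equivalent to an effective divisor $E_0$ whose support is the whole exceptional divisor. So a $(K_{Y_0}+\Delta_0)$-minimal model program over $Y$ is also one for the klt pair $(Y_0,\Delta_0-\epsilon E_0)$, with $\epsilon>0$ small, and by \cite{BCHM} there is one which terminates:
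\[
(Y_0,\Delta_0)\dashrightarrow(Y_1,\Delta_1)\dashrightarrow\dots\dashrightarrow(Y_s,\Delta_s).
\]
These pairs are $\QQ$-factorial and dlt. Only components of $E_0$ are contracted, and by the negativity lemma all of them are. Hence $\xi\in A^0(Y_s)$. We show by descending induction that $\xi\in A^0(Y_t)$ for all $t$. A flip does not change $A^0$. So assume that $Y_t\to Y_{t+1}$ contracts a prime divisor $E$ and that $\xi\in A^0(Y_{t+1})$. We must prove that $\eta:=\partial_E\xi$ is zero.

Since $E$ has coefficient one in $\Delta_t$, it is normal, and adjunction gives a dlt pair $(E,\Delta_E)$. Let $E\to T$ be the Stein factorization of the map from $E$ to its image, and put $L=k(T)$. The fibers have positive dimension, and both $-(K_E+\Delta_E)$ and $-E|_E$ are ample over $T$. Let $P$ be the generic fiber over $T$ of a resolution of $E$. It is birational to a log Fano variety and hence rationally connected \cite{Zh}. By (C2) we have $\eta\in A^0(E)$. The proposition for $E$ gives $\eta\in A^0(P)$, and so $\eta\in A(L)$ by Lemma \ref{lemma:rc}.

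Choose $l>0$ such that $lE$ is Cartier, with local equations $f_a$ on an open cover $(U_a)$ of $Y_t$. Put $s_a=\partial_E(\{f_a\}\xi)$. On $U_a$ the element $\{f_a\}\xi$ has no residue except along $E$. By (C2) and the proposition for $E\cap U_a$, we get $s_a\in A^0(P_a)$, where $P_a$ is the preimage of $U_a$ in $P$. If $u_{ab}$ denotes the restriction of $f_a/f_b$ to $E$, then
\[
s_a-s_b=-\{u_{ab}\}\eta .
\]
Choose a smooth projective connected curve $C$ over $L$ with a morphism to $P$ whose image is not contracted in $E$, and pull these relations back to $C$ using (C3). Fix an index $a$ such that $P_a$ meets the image of $C$. At a closed point $x\in C$ lying over $P_b$, the residue of $s_a$ is $-\ord_x(u_{ab})\,\eta$. The $u_{ab}$, for varying $b$, define a rational section of $\Ocal(-lE)|_C$. So (C4) says that $\deg(\Ocal(-lE)|_C)\cdot\eta=0$. This degree is positive, and therefore $\eta=0$.
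\end{proof}

\subsection{A vanishing criterion}

Let $(Y,D)$ be a projective dlt pair with $D$ reduced. Its \emph{strata} are $Y$ and the irreducible components of the intersections of components of $D$. We say that $(Y,D)$ is a \emph{maximal log Calabi--Yau pair} if $K_Y+D\sim0$ and some stratum is a point.

Every stratum $W$ of such a pair is normal, and adjunction makes it a dlt log Calabi--Yau pair whose log canonical centers are the strata properly contained in $W$ \cite[\S4.2]{Ko}. All minimal strata have the same dimension \cite[4.40]{Ko}, so $W$ contains a stratum which is a point. Since every log canonical center dominates the base of the maximal rationally connected fibration \cite[18 and Proposition 19]{KX}, it follows that \emph{every stratum is rationally connected}.

\begin{proposition}\label{prop:criterion}
Suppose that for every function field $L$ over $k$ we are given a subgroup $A'(L)\subset A(L)$. Assume that these subgroups are preserved by residues at divisorial valuations and that $A'(L)\cap A(k)=0$. Let $(Y,D)$ be a maximal log Calabi--Yau pair. Then
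\[
A'(k(Y))\cap A^0(Y\smallsetminus D)=0 .
\]
\end{proposition}

\begin{proof}
We prove the following for each stratum $W$, by induction on its dimension: if $\xi\in A'(k(W))$ has no residue along the prime divisors of $W$ which are not strata, then $\xi=0$.

Let $W'\subset W$ be a stratum of codimension one, and $x$ a prime divisor of $W'$ which is not a stratum. Then $x$ lies on no other codimension one stratum of $W$, because a component of an intersection of strata is a stratum. So $\partial_x\partial_{W'}\xi=0$ by (C2). As $\partial_{W'}\xi\in A'(k(W'))$, the induction hypothesis gives $\partial_{W'}\xi=0$. Thus $\xi\in A^0(W)$. By Proposition \ref{prop:purity}, $\xi$ lies in $A^0$ of a resolution of $W$, and then in $A(k)$ by Lemma \ref{lemma:rc}. Hence $\xi=0$.
\end{proof}

\section{The character variety of a K\"ahler group}\label{sect:character}

From now on $\Gamma=\pi_1(X,x_0)$, where $X$ is a compact K\"ahler manifold of positive dimension with K\"ahler form $\kappa$. Until Theorem \ref{thm:model} we work over $\CC$.

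\subsection{The circle action and the energy}

A hermitian metric $h$ on a flat bundle $(V,\nabla)$ gives a decomposition $\nabla=\nabla^h+\psi$, where $\nabla^h$ is a unitary connection and $\psi$ is a $1$-form with values in hermitian endomorphisms. The metric is \emph{harmonic} if it is critical for the squared $L^2$-norm $\|\psi\|^2$, in which case it minimizes it. A harmonic metric exists if and only if $\nabla$ is semisimple, and $\psi$ does not depend on its choice \cite{Co}. We thus have a function
\[
\Ecal=1+\|\psi\|^2
\]
on $\chi_r$. For irreducible $\nabla$ the harmonic metric is unique up to a scalar, and by the implicit function theorem it can be chosen to depend smoothly on parameters.

Let $R_\alpha$ be the real operator on $1$-forms which is $e^{\sqrt{-1}\alpha}$ in type $(1,0)$ and $e^{-\sqrt{-1}\alpha}$ in type $(0,1)$. If $h$ is harmonic for $\nabla$, then
\[
\nabla_\alpha=\nabla^h+R_\alpha\psi
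\]
is flat and has $h$ as a harmonic metric \cite[\S1 and \S4]{Si}. This defines an action of the circle on $\chi_r$. It commutes with direct sums, and so preserves the locus $\chi_r^\irr$ of irreducible representations.

\begin{lemma}\label{lemma:energy}
The circle action and the function $\Ecal$ are continuous. If $t_1,\dots,t_N$ are traces which generate $\Ocal(\chi_r)$, and $\ell_0=\log(2+\sum|t_a|)$, then $\Ecal/\ell_0^2$ is bounded above and below by positive constants.
\end{lemma}

\begin{proof}
We view a metric as an equivariant map from the universal cover of $X$ to $\GL_r(\CC)/\mathrm U(r)$. Fix a finite symmetric set of generators of $\Gamma$. Represent a point of $\chi_r$ by a semisimple $\rho$ for which the tuple of images of the generators has minimal norm in its conjugacy class. The tuples of matrices with this minimality property form a closed cone, on which the traces of nonempty words have no common zero but the origin. By homogeneity, the norm of our tuple is bounded by a polynomial in the $|t_a|$. So the generators move the base point of $\GL_r(\CC)/\mathrm U(r)$ by $O(\ell_0)$. Geodesic coning over a fixed triangulation of $X$ then gives an equivariant map with Lipschitz constant $O(\ell_0)$, whence $\Ecal=O(\ell_0^2)$.

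Conversely, the Bochner formula for harmonic maps to a target of nonpositive curvature gives $\sup|\psi|\le C\|\psi\|$, with $C$ independent of $\rho$. This bounds the logarithm of the norm of the monodromy along a fixed loop by a multiple of $\|\psi\|$, and so $\ell_0^2=O(\Ecal)$.

Along a convergent sequence in $\chi_r$, the harmonic maps, normalized at $x_0$, are therefore uniformly Lipschitz. By elliptic regularity every subsequence has a further subsequence which converges smoothly, and the limit is an equivariant harmonic map for a representation with the limiting character. This proves the continuity statements.
\end{proof}

The Zariski tangent space of $\chi_r$ at an irreducible $\nabla$ is $H^1(X,\End V)$, which we identify with the space of harmonic $1$-forms for a harmonic metric. On $1$-forms with values in $\End V$ we have the antilinear isometry
\[
j(u)=R_{\pi/2}(u^*),\qquad j^2=-1 ,
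\]
where $u^*$ is the adjoint of $u$.

\begin{lemma}\label{lemma:even}
Let $Z$ be a reduced closed subscheme of a product $\chi_{r_1}^\irr\times\dots\times\chi_{r_s}^\irr$ which is invariant under the circle. Then its smooth locus $Z^\sm$ and its irreducible components are invariant, and the tangent spaces of $Z^\sm$ are preserved by $j$. In particular, every component of $Z$ has even dimension.
\end{lemma}

\begin{proof}
We first compute the derivative of the action, which can be done one factor at a time. A smooth family of irreducible representations is locally given by connections $\nabla_s$ on a fixed bundle $V$ for which a fixed metric $h$ is harmonic. Write a derivative of this family as $u=a+\phi$, with $a$ skew-hermitian and $\phi$ hermitian. Then $\nabla u=0$. Differentiating the equation $\langle\psi,\nabla^h\epsilon\rangle=0$, valid for hermitian sections $\epsilon$ of $\End V$, gives
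\[
0=\langle\phi,\nabla^h\epsilon\rangle+\langle\psi,[a,\epsilon]\rangle
=\langle\phi,\nabla^h\epsilon\rangle+\langle a,[\psi,\epsilon]\rangle
=\operatorname{Re}\langle u,\nabla\epsilon\rangle .
\]
After a unitary gauge transformation depending on $s$, we may assume that at a given parameter value $u$ is also orthogonal to the unitary gauge orbit, that is, to $\nabla\epsilon$ for skew-hermitian $\epsilon$. Then $u$ is harmonic. The map $\nabla\mapsto\nabla_\alpha$ is an affine isometry of the space of connections which commutes with unitary gauge transformations. So the derivative $L_\alpha u=a+R_\alpha\phi$ of the rotated family is harmonic for the same reasons.

Rotation by $\alpha$ is thus a homeomorphism of $Z$ which immerses $Z^\sm$ in an ambient affine space, with derivative $L_\alpha$. A complex variety is nonsingular at any point where it is a differentiable submanifold \cite[\S2]{Mi}. Hence $Z^\sm$ is invariant, and so are its connected components and their closures. Finally, $L_{\pi/2}$ maps tangent spaces of $Z^\sm$ onto tangent spaces, these are complex subspaces, and
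\[
L_{\pi/2}^{-1}\big(\sqrt{-1}\,L_{\pi/2}u\big)=\sqrt{-1}\,R_{\pi/2}(\phi-a)=\sqrt{-1}\,j(u).
\]
So they are preserved by $j$.
\end{proof}

Let now $Z$ be an irreducible component of $\chi_r$, with its reduced structure, which meets $\chi_r^\irr$. Let $d$ be its dimension and $M$ its normalization. We regard $M^\circ=Z^\sm\cap\chi_r^\irr$ as an open subset of $M$.

\begin{proposition}\label{prop:MA}
The complement of $M^\circ$ in $M$ has codimension at least two. On $M^\circ$, the function $\Ecal$ is smooth and strictly plurisubharmonic, and there is a nowhere vanishing algebraic $d$-form $\Omega$ such that
\[
(dd^c\Ecal)^d=|\Omega|^2 .
\]
\end{proposition}

\begin{proof}
Lemma \ref{lemma:even}, applied to $\chi_r^\irr$, shows that $Z\cap\chi_r^\irr$ is invariant and that $d$ is even. By continuity $Z$ is invariant. The singular locus of $Z\cap\chi_r^\irr$ is invariant too, so its components have even dimension. The reducible locus of $Z$ is covered by the images of the quasi-finite direct sum maps $\prod_a\chi^\irr_{r_a}\to\chi_r$ with at least two factors. The preimages of $Z$ under these maps are invariant, so their components also have even dimension. All these dimensions are less than $d$, which proves the first assertion.

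Consider the function $q(\nabla)=\|\psi\|^2$ on the complex affine space of all connections on $(V,h)$. The form $dd^cq$ is a positive multiple of the K\"ahler form of the $L^2$-metric. Let $\nu:s\mapsto\nabla_s$ be a local family over $M^\circ$ as in the previous proof, so that $\Ecal=1+q\circ\nu$. The derivative of $\nu$ is complex linear modulo the image of $\nabla$. This image is a complex subspace, on which $dq$ vanishes because $h$ is harmonic. Hence $d^c\Ecal=\nu^*d^cq$, and $dd^c\Ecal=\nu^*dd^cq$. At a given point we may arrange that the derivative of $\nu$ has harmonic values. So $dd^c\Ecal$ is a constant positive multiple of the K\"ahler form of the $L^2$-metric on harmonic forms.

On the other hand, we have the Goldman form
\[
\omega(u,v)=\int_X\tr(u\wedge v)\wedge\kappa^{\dim X-1}.
\]
It is algebraic on $M^\circ$, being the contraction of the form $\Psi_2$ of \cite{BL} with an element of $H_2(\Gamma,\RR)$. On $1$-forms, the Hodge star is a constant multiple of $R_{\pi/2}(-)\wedge\kappa^{\dim X-1}$. Therefore $\omega(u,jv)$ is a constant nonzero multiple of $\langle u,v\rangle$. By Lemma \ref{lemma:even}, each tangent space of $M^\circ$ has an orthonormal basis of the form $u_1,ju_1,\dots,u_{d/2},ju_{d/2}$, and in this basis $\omega$ is a fixed multiple of the standard symplectic form. So a suitable multiple $\Omega$ of $\omega^{d/2}$ is as required.
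\end{proof}

\subsection{A log Calabi--Yau model}

We put $k=\Qbar\subset\CC$. The varieties $Z$, $M$ and $M^\circ$ are defined over $k$.

\begin{theorem}\label{thm:model}
There is a maximal log Calabi--Yau pair $(Y,D)$ over $k$, with $Y$ birational to $Z$, such that every prime divisor of $Y$ not contained in $D$ has a center on $Z$.
\end{theorem}

\begin{proof}
We may assume $d>0$. Embed $M$ as a closed subvariety of an affine space, with coordinates $g=(g_1,\dots,g_N)$. Let $Y_0$ be a projective resolution of the closure of $M$ in $\PP^N$ which is an isomorphism over $M^\circ$, and in which the complement of $M^\circ$ is a divisor with simple normal crossings. Let $H$ be the pull-back of the hyperplane at infinity and $D_0$ its support. Then $H$ is big and $\widetilde M=Y_0\smallsetminus D_0$ is a resolution of $M$. The function
\[
\ell=1+\tfrac12\log(1+|g|^2)
\]
is a plurisubharmonic exhaustion of $\widetilde M$, and $(dd^c\ell)^d$ has finite positive mass. If $t$ is a local equation of $H$, then $\ell+\log|t|$ is locally bounded. Since $M$ is finite over $Z$, Lemma \ref{lemma:energy} gives a constant $c\ge1$ with
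\begin{equation}\label{eqn:growth}
c^{-1}\ell^2\le\Ecal\le c\,\ell^2 .
\end{equation}

The function $\Ecal$ is continuous on $\widetilde M$ and plurisubharmonic off a divisor, hence plurisubharmonic. Its Monge--Amp\`ere measure $\mu=(dd^c\Ecal)^d$ is locally finite and gives no mass to divisors \cite{BT}. So $\mu=|\Omega|^2$ on all of $\widetilde M$, and $\Omega$, being locally square integrable, is regular there.

We shall use the comparison principle of \cite{BT}. Let $G\subset\widetilde M$ be open and relatively compact, and let $w_1,w_2$ be continuous plurisubharmonic functions on $\widetilde M$ with $w_1>w_2$ on $\partial G$. Then
\begin{equation}\label{eqn:comparison}
\int_{G\cap\{w_1<w_2\}}(dd^cw_2)^d\le\int_{G\cap\{w_1\le w_2\}}(dd^cw_1)^d .
\end{equation}
Indeed, the Monge--Amp\`ere measures of $w_1$ and $\max(w_1,w_2)$ have the same mass on $G$ by Stokes' theorem, and they agree on the open set $\{w_1>w_2\}$.

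\smallskip
\emph{Step 1: the volume $\mu\{\ell<R\}$ is comparable to $R^d$ as $R\to\infty$.}
For the upper bound, apply \eqref{eqn:comparison} with $G=\{\ell<3R\}$, $w_1=10cR(\ell-2R)$ and $w_2=\Ecal$. As $w_1<0$ on $\{\ell<R\}$, this gives
\[
\mu\{\ell<R\}\le(10cR)^d\int_{\widetilde M}(dd^c\ell)^d .
\]
For the lower bound, take $G=\{\ell<2cR\}$, $w_1=\Ecal$ and $w_2=R\ell$. This gives
\[
R^d\int_{\{\ell<R/c\}}(dd^c\ell)^d\le\mu\{\ell<2cR\}.
\]

\smallskip
\emph{Step 2: the divisor $E=\operatorname{div}(\Omega)+D_0$ is effective, and $d$ components of $D_0$ meet at a point outside its support.}
A pole of $\Omega$ of order at least two along a component of $D_0$ would make $\mu\{\ell<R\}$ grow exponentially. So $E$ is effective. Its support lies in $Y_0\smallsetminus M^\circ$. Cover $Y_0$ by finitely many polydiscs adapted to this normal crossing divisor. If $D_0$ is given in one of them by $t_1\cdots t_s=0$, and $E$ has multiplicity $e_a$ along $t_a=0$, then $\mu$ has density $O(\prod_{a\le s}|t_a|^{2e_a-2})$. The polydisc thus contributes $O(R^{s'})$ to $\mu\{\ell<R\}$, where $s'$ is the number of $a\le s$ with $e_a=0$. By Step 1 we have $s'=d$ for some polydisc, and its center is the required point.

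\smallskip
\emph{Step 3: for each integer $q>0$, the dimension of $H^0(Y_0,\Ocal(mE+qH))$ is bounded independently of $m>0$.}
Let $f$ be a nonzero rational function in this space. It is regular on $M^\circ$, hence on the normal variety $M$ by Proposition \ref{prop:MA}. So it is a polynomial in $g$. Let $\lambda$ be the least real number with $\operatorname{div}(f)+\lambda H\ge0$. Put $a=c+4$ and $b=ac$. It suffices to show that $\lambda<(q+1)ab$, for then $f$ lies in a finite-dimensional space which does not depend on $m$. Suppose the contrary. In what follows, constants may depend on $f$ and $m$.

Let $\|\Omega\|$ be the pointwise norm of $\Omega$ for a smooth metric on $\Ocal(K_{Y_0}+D_0)\cong\Ocal(E)$. Then $|f|\cdot\|\Omega\|^m=O(e^{q\ell})$, so that $\|\Omega\|=O(e^{-R/m})$ on the set
\[
S_R=\{\ell<R,\ \log|f|>(q+1)R\}.
\]
The volume form $\mu/\|\Omega\|^2$ has logarithmic poles along $D_0$ and gives $\{\ell<R\}$ a mass $O(R^d)$. Hence
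\begin{equation}\label{eqn:small}
\mu(S_R)=O(R^de^{-2R/m}).
\end{equation}

The plurisubharmonic function $u=\lambda^{-1}\max(\log|f|,0)$ satisfies $u\le\ell+O(1)$. By the minimality of $\lambda$, there is a sequence of points $x$, tending to a general point of a component of $D_0$, along which $u(x)\ge\ell(x)-O(1)$. For such a point put $R=\ell(x)$. Since $f$ is a polynomial, there is a constant $\beta>0$ such that $|f-f(x)|\le1$ on
\[
B_x=\{|g-g(x)|<e^{-\beta R}\}\subset\widetilde M .
\]
Put $G=\{\ell<bR\}$ and $v=\frac12\log\big(|g-g(x)|^2+e^{-2\beta R}\big)$. There is a constant $\epsilon>0$ with $|\epsilon v|\le R$ on the closure of $G$. Consider the plurisubharmonic function
\[
w=aRu+\epsilon Rv-2R^2 .
\]
For large $R$ we have $B_x\subset G$, and \eqref{eqn:growth} gives the following.
\begin{itemize}
\item On $\partial G$ we have $w\le(ab-1)R^2+O(R)<abR^2\le\Ecal$.
\item On $B_x$ we have $w\ge(c+1)R^2-O(R)>\Ecal$.
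\item On $G\cap\{\Ecal\le w\}$ we have $aRu>R^2$, so $\log|f|>\lambda R/a\ge(q+1)bR$.
\end{itemize}
It now follows from \eqref{eqn:comparison} that
\[
(\epsilon R)^d\int_{B_x}(dd^cv)^d\le\int_{G\cap\{\Ecal<w\}}(dd^cw)^d\le\mu(S_{bR}).
\]
On $B_x$, the form $dd^cv$ is at least a fixed multiple of $e^{2\beta R}dd^c|g|^2$. By Lelong's lower bound for the volume of an analytic set in a ball centered at one of its points, $\int_{B_x}(dd^cv)^d$ is bounded below by a positive constant. This contradicts \eqref{eqn:small} as $R\to\infty$.

\smallskip
\emph{Step 4: the minimal model.}
As $H$ is big, every divisor on $Y_0$ is linearly equivalent to one which is $\le qH$ for some $q$. So Steps 2 and 3 say that $K_{Y_0}+D_0\sim E$ has numerical dimension zero in the sense of Nakayama. For a $\QQ$-factorial projective dlt pair with this property, Gongyo \cite{Gon} proved that a minimal model program with scaling terminates, in a dlt pair whose log canonical divisor is numerically trivial. Let $(Y,D)$ be the outcome for $(Y_0,D_0)$. The program can be run over $k$, since extremal contractions and flips are unaffected by the extension $k\subset\CC$.

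The transform of $E$ on $Y$ is effective and numerically trivial, hence zero. So $K_Y+D\sim0$. Each curve contracted along the way has negative intersection with the transform of $E$, and so lies in its support. The map $Y_0\dashrightarrow Y$ is therefore an isomorphism near the point found in Step 2, and $(Y,D)$ is maximal. Finally, a prime divisor of $Y$ not contained in $D$ is the transform of a prime divisor of $\widetilde M$, and so has a center on $Z$.
\end{proof}

\section{The universal class}\label{sect:universal}

\subsection{Regulators of a family}

Let $U$ be a smooth affine complex variety and $1\le n<i$. As $2n-i<n$, the real Deligne cohomology group $H^{2n-i}_{\mathcal D}(U,\RR(n))$ is $H^{2n-i-1}(U,\CC/\RR(n))$. Beilinson's Chern character \cite{Be} is thus a map
\[
\reg_n:K_i(U)_\QQ\longrightarrow H^{2n-i-1}(U,\RR(n-1)).
\]
It factors through the part of weight $n$.

\begin{proposition}\label{prop:regulator}
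Let $\rho:\Gamma\to\GL_r(\Ocal(U))$ be a family of irreducible representations, let $z\in H_i(\Gamma,\QQ)$ and let $n<i$. Then $\reg_n[\rho,z]=0$.
\end{proposition}

\begin{proof}
Put $G=\GL_r(\CC)$. The regulator is defined by the universal class $\ch_n\in H^{2n}_{\mathcal D}(B_\bullet G,\RR(n))$. This class is additive for block sums, and so it kills decomposable homology classes. Hence $\reg_n[\rho,z]$ is obtained by pulling $\ch_n$ back along $U\times B_\bullet\Gamma\to B_\bullet G$ and contracting with $z$.

We extend this construction to differentiable families. The projection $\CC\to\RR(n-1)$ with kernel $\RR(n)$ maps the Deligne complex $\RR(n)\to\Ocal\to\dots\to\Omega^{n-1}$ to $\mathcal A^{<n}[-1]$, where $\mathcal A^{<n}$ is the complex of $\RR(n-1)$-valued $C^\infty$ forms of degree $<n$. Let $\beta_n\in H^{2n-1}(B_\bullet G,\mathcal A^{<n})$ be the image of $\ch_n$. For a $C^\infty$ family $\sigma$ of homomorphisms $\Gamma\to G$ over a manifold $T$, pulling back $\beta_n$ and contracting with $z$ gives
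\[
\beta_n(\sigma,z)\in H^{2n-i-1}(\mathcal A^{<n}(T))=H^{2n-i-1}(T,\RR(n-1)).
\]
The equality holds because $2n-i-1<n-1$. This class is natural in $T$. It is therefore unchanged by a smooth homotopy of $\sigma$. For $\sigma=\rho$ it is $\reg_n[\rho,z]$.

Let $\theta(A)={}^t\!\bar A^{-1}$ be the Cartan involution of $G$. The inverse transpose multiplies $\ch_n$, and hence $\beta_n$, by $(-1)^n$. Since the universal bundle is defined over $\RR$, complex conjugation on $G$ takes $\beta_n$ to $\bar\beta_n=(-1)^{n-1}\beta_n$. So $\theta^*\beta_n=-\beta_n$, and it suffices to find a smooth homotopy from $\rho$ to $\theta\circ\rho$.

For $s\in U$, give the flat bundle of $\rho_s$ the harmonic metric whose matrix $h_s$ on the fiber $\CC^r$ at $x_0$ has determinant one. The monodromies on this fiber of the rotated connections $\nabla_{s,\alpha}$ form a smooth family over $U\times[0,\pi]$, which is $\rho$ for $\alpha=0$. The connection $\nabla_\pi=\nabla^h-\psi$ is adjoint to $\nabla$ with respect to $h$. So for $\alpha=\pi$ the monodromy is $h_s^{-1}(\theta\circ\rho_s)h_s$. Conjugating it by $h_s^t$, for $0\le t\le1$, completes the homotopy.
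\end{proof}

\subsection{The generic representation}

The class $[\rho,z]$ is natural in the ring, invariant under conjugation and additive for direct sums. Over a field $F$ it depends only on the semisimplification of $\rho$. Indeed, a filtered representation and its associated graded are two fibers of a representation over $F[t]$, and $K_i(F[t])=K_i(F)$. Also, a field extension induces an injection on rational $K$-theory which respects weights, so we may enlarge $F$ when convenient.

Let $Z$ be a component of $\chi_r$ over $k=\Qbar$ which meets $\chi_r^\irr$. Its generic point is the character of an absolutely irreducible representation $\rho'$ over a finite Galois extension $L'$ of $k(Z)$. The Galois conjugates of $\rho'$ are isomorphic to $\rho'$. So $[\rho',z]$ is Galois invariant and comes from a unique class
\[
\xi_Z\in K_i(k(Z))_\QQ .
\]

\begin{lemma}\label{lemma:unramified}
Let $v$ be a divisorial valuation of $k(Z)$ with a center on $Z$, and $\Ocal'\subset L'$ the ring of a valuation above it. Then $\rho'$ is conjugate to a representation over $\Ocal'$, and $\partial_v\xi_Z=0$.
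\end{lemma}

\begin{proof}
The $\Ocal'$-span of $\rho'(\Gamma)$ is a ring which spans the full matrix algebra over $L'$, by Burnside's theorem. The trace form is $\Ocal'$-valued on it, because $v$ has a center on $Z$. So it is a finitely generated $\Ocal'$-module and preserves a lattice. Hence $[\rho',z]$ comes from $K_i(\Ocal')_\QQ$ and has residue zero. This residue is the image of $\partial_v\xi_Z$ multiplied by the ramification index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first treat $\xi_Z$. Take $A=K_\bullet(-)_\QQ$. For a function field $L$ over $k$ and $1\le n<i$, consider the classes in $K_i^{(n)}(L)$ with the following property: for every embedding $k\to\CC$, their image under $\reg_n$ vanishes on some dense Zariski open subset of the resulting complex model of $L$. Let $A'(L)$ be the sum of these subspaces over all such $n$ and $i$.

A residue lowers both degree and weight by one \cite{So}. By the Riemann--Roch theorem for Deligne cohomology \cite{Gi, Ja}, the regulator takes it to the topological residue near the generic point of the divisor. So the $A'(L)$ are preserved by residues. By Borel's theorem \cite{Bo} and the comparison of his regulator with Beilinson's \cite{Be, Bu}, the group $K_i^{(n)}(k)$ with $n<i$ is zero unless $i=2n-1$, and in that case the regulators at the various embeddings are jointly injective on it. As these take values in $H^0$, we get $A'(L)\cap A(k)=0$.

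For $n<i$, the weight $n$ part of $\xi_Z$ lies in $A'(k(Z))$. To see this, spread $\rho'$ out over a finite \'etale cover of a small affine open subset of $M^\circ$, and apply Proposition \ref{prop:regulator} for each embedding of $k$; pull-back to a finite cover is injective on real cohomology. By Lemma \ref{lemma:unramified}, this part also lies in $A^0(Y\smallsetminus D)$ for the pair $(Y,D)$ of Theorem \ref{thm:model}. So it is zero by Proposition \ref{prop:criterion}. Thus $\xi_Z\in K_i^M(k(Z))_\QQ$.

The general case follows by induction on $r$. After enlarging $F$, we may assume that $F\supset k$ and that $\rho$ is given by an $F$-point of a resolution $S$ of an irreducible component of $\Hom(\Gamma,\GL_r)_k$. Let $\Ocal$ be the local ring of $S$ at the image of this point. Then $[\rho,z]$ is the image of the class of the tautological representation in $K_i(\Ocal)_\QQ$. This group injects into $K_i(k(S))_\QQ$ by Quillen's theorem on the Gersten conjecture \cite[\S7]{Qu}. So it is enough to treat the tautological representation over $k(S)$.

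If that representation is not absolutely irreducible, we semisimplify it over an algebraic closure and apply the induction hypothesis. If it is, then $S$ dominates a component $Z$ as above, because the irreducible representations form a $\PGL_r$-torsor over $\chi_r^\irr$. Its class is then the image of $\xi_Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The natural map from $H_3(\SL_2(\CC),\QQ)$ to $K_3(\CC)_\QQ/K_3^M(\CC)_\QQ$ is an isomorphism \cite{Sa}, which gives (1). Passing to the dual representation acts on $K_i^M(F)_\QQ$ by $(-1)^i$, which gives (2). For (3), apply Theorem \ref{thm:main} to the function field of $S$ and use that the $K$-theory of each local ring of $S$ injects into that of this field.
\end{proof}

\subsection{Comparison with the characteristic forms}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
The formula \eqref{eqn:cocycle} defines a class in $H^n(\GL(F),\Omega^n_{F/k})$ which is additive for block sums. So it kills decomposables and defines a map $K_n(F)_\QQ\to\Omega^n_{F/k}$, the Dennis trace, which takes $[\rho,z]$ to $\Psi_n(\rho,z)$. Consider the character of $\ZZ^n$ which sends the generators to $f_1,\dots,f_n\in F^\times$, and the fundamental class of $\ZZ^n$. The associated $K$-theory class is $\pm\{f_1,\dots,f_n\}$, and the value of \eqref{eqn:cocycle} is $n!\,\dlog f_1\wedge\dots\wedge\dlog f_n$. So on $K_n^M(F)_\QQ$ our map is $\pm\, n!\,\dlog$, and the first assertion follows from Theorem \ref{thm:main}. As $\dlog$ kills $k^\times$, it also follows that (2) implies (1).

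For the converse, note that the ideals $k^\times\cdot K^M_\bullet(L)_\QQ$ are preserved by restrictions, norms and residues. So
\[
A(L)=K^M_\bullet(L)_\QQ\,\big/\,k^\times\cdot K^M_\bullet(L)_\QQ
\]
is a cycle module over $k$. Let $A'(L)$ be the kernel of $\dlog:A(L)\to\Omega^\bullet_{L/k}$. These subgroups are preserved by residues, since $\dlog$ takes the tame symbol to the Poincar\'e residue. They meet $A(k)$ trivially, since $A(k)$ is just $\QQ$ in degree zero. If (1) holds, then the image of $\xi_Z$ in $A(k(Z))$ lies in $A'(k(Z))$. It is therefore zero, by Lemma \ref{lemma:unramified}, Theorem \ref{thm:model} and Proposition \ref{prop:criterion}. This proves (2) when the character of $\rho$ is the generic point of $Z$.

Any other point of $Z$ is the center of a divisorial valuation of $k(Z)$. Let $\Ocal'$ be as in Lemma \ref{lemma:unramified}, with uniformizer $\varpi$. The specialization map $\xi\mapsto\partial(\{\varpi\}\xi)$ preserves $k^\times\cdot K^M_\bullet$ and takes $[\rho',z]$ to the class of the reduction of $\rho'$, up to sign. Over a common field extension, this reduction has the same semisimplification as $\rho$. Since field extensions are injective on $A$, we obtain (2).
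\end{proof}

\begin{remark}
The specialization just used also proves Theorem \ref{thm:main} in characteristic $p$ for every representation which lies in the closure of the generic fiber of the $\ZZ$-scheme $\Hom(\Gamma,\GL_r)$. For given $\Gamma$ and $r$, this covers all representations in all but finitely many characteristics.

Two questions are left open. We do not know whether the vanishing in Corollary \ref{cor:main}(3) holds globally on $S$. Nor do we know whether condition (1) of Theorem \ref{thm:forms} forces $[\rho,z]$ itself to vanish.
\end{remark}

\end{document}
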